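\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
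\DeclareMathOperator*{\Avg}{Avg}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A uniform spectral gap in $\cH(1,1)$]{A uniform spectral gap for arithmetic Teichm\"uller curves in $\cH(1,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\SL(2,\ZZ)$-orbit graphs of primitive origamis in $\cH(1,1)$ form an expander family. This is the analogue of McMullen's expander conjecture for the principal stratum in genus two. More generally, the Teichm\"uller curves generated by torus covers in $\cH(1,1)$ of sufficiently large degree have a spectral gap which depends neither on the degree nor on the torsion order of the branch points. The proof transfers Selberg's $3/16$ theorem from a space of symplectic grids, by means of a rigidity theorem for positive definite kernels on pairs of translation surfaces with equal periods.
\end{abstract}
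\maketitle

\section{Introduction}

The group $\SL(2,\RR)$ acts on every stratum of unit area Abelian differentials, so each ergodic invariant probability measure gives a unitary representation of this group. All these representations have a spectral gap. This is due to A.~Avila, S.~Gou\"ezel and J.-C.~Yoccoz~\cite{AGY} for Masur--Veech measures, and to Avila and Gou\"ezel~\cite{AG}, together with A.~Eskin and M.~Mirzakhani~\cite{EM}, in general. The gap determines the rate of mixing of the Teichm\"uller flow~\cite{Ra}. For a closed orbit it is measured by the first eigenvalue $\lambda_1$ of the Laplacian on the Teichm\"uller curve.

The gap is not uniform over all strata: C.~Matheus and G.~Weitze-Schmith\"usen~\cite{MW} exhibited origamis of genus $48k+3$ for which it is $O(1/k)$. Their examples leave open what happens in a \emph{fixed} genus. In genus one the Veech groups are congruence groups, and Selberg's theorem~\cite{Se} gives $\lambda_1\geq 3/16$. Already in genus two the Veech groups are in general not congruence groups, so Selberg's theorem does not apply to them.

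C.~McMullen conjectured that the $\SL(2,\ZZ)$-orbit graphs of primitive origamis in $\cH(2)$ are expanders, see~\cite[Conjecture~1.1]{JM2}. The evidence that we know of is indirect. L.~Jeffreys and Matheus showed that these graphs are eventually non-planar~\cite{JM1} and that their genus tends to infinity~\cite{JM2}. They obtained the second statement in $\cH(1,1)$ as well, assuming a conjectural classification of the orbits (on which see also~\cite{Du}).

In this note we prove expansion in $\cH(1,1)$. Let $(M,\omega)\in\cH(1,1)$ be an origami and let $\Lambda_1$ be its lattice of absolute periods. Its \emph{degree} $d$ is the degree of the covering $M\to\RR^2/\Lambda_1$. The two branch points differ by a torsion point, whose order can be arbitrary. The origami is \emph{reduced} if its relative periods generate $\ZZ^2$. A primitive origami with $n$ squares is reduced and has degree $n$. Apart from the curve of the regular decagon, every Teichm\"uller curve in $\cH(1,1)$ is generated by a reduced origami~\cite{Mc2}.

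\begin{theorem}\label{t.A}
There are $d_0\in\mathbb N$ and $c_0>0$ such that the following holds.
\begin{enumerate}
\item[i)] The Teichm\"uller curve of any origami in $\cH(1,1)$ of degree at least $d_0$ satisfies $\lambda_1\geq c_0$.
\item[ii)] The $\SL(2,\ZZ)$-orbit graphs of all primitive origamis in $\cH(1,1)$ form an expander family. So do the orbit graphs of all reduced origamis in $\cH(1,1)$ of degree at least $d_0$.
\end{enumerate}
\end{theorem}

Two consequences hold without any restriction on the degree.

\begin{corollary}\label{c.A}
There is $C>0$ such that, for every reduced origami in $\cH(1,1)$, the gonality of its Teichm\"uller curve is at least $1/C$ times the hyperbolic area, and its orbit graph $\mathcal G$ has diameter at most $C\log|\mathcal G|$.
\end{corollary}

Our constants are not effective. We do not obtain a uniform gap when $d<d_0$ is fixed and the torsion order grows. Nor do we treat $\cH(2)$, since the proof moves one zero relative to the other.

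The idea is the following. After a choice of frame, the periods of a surface define a point of a homogeneous space $Y$, and an arithmetic Teichm\"uller curve is sent into a closed orbit $X\subset Y$ to which Selberg's theorem applies. On the other hand, the space of frames has spectrum in $[0,1/8]$, because the second Lyapunov exponent of $\cH(1,1)$ is $1/2$. Suppose that the curves carry almost invariant functions $f_n$ of mean zero. We multiply $f_n$ by a low energy function on the space of frames and push the product to $X$. Since $1/8<3/16$, this contradicts Selberg's theorem, unless there is cancellation between different surfaces with the same periods. Most of the work consists in showing that the values of $f_n$ at two such surfaces are asymptotically uncorrelated.

Several ingredients are borrowed. The relation between Teichm\"uller curves and Hilbert modular surfaces, and the description of isoperiodic leaves in genus two, are McMullen's~\cite{Mc1,Mc4}. A.~Kappes and M.~M\"oller~\cite{KM} studied our curves through the universal Abelian surface. Connectedness of isoperiodic sets was used to import homogeneous dynamics in~\cite{CDF,Wi}. Playing Selberg's bound against the spectrum of a space of infinite volume is in the spirit of~\cite{BS,Sh}. We also use the classical arguments of Kazhdan, Mautner, L\"owner and van der Corput.

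Section~\ref{s.grids} sets up the map to $Y$, and Section~\ref{s.frames} produces the low energy functions. Section~\ref{s.kernels} contains the rigidity theorem: an invariant positive definite kernel on pairs of surfaces with equal periods which decays at infinity is supported on the diagonal. In Section~\ref{s.decay} we show that the correlations of the $f_n$ do decay. These two sections are independent of each other. Section~\ref{s.proof} concludes, and Appendix~\ref{a.A} proves an equidistribution lemma.

\medskip
\noindent\textbf{A word on notation.} We let $G=\SL(2,\RR)$ act on the first factor of $\RR^4=\RR^2\oplus\RR^2$, and $L=\SL(2,\RR)\ltimes\RR^2$ act on the second factor by affine maps. We write $L=L_0\ltimes N$ and $\ell=(A,b)$, and $\|\ell\|$ is the norm of $\ell$ as a $3\times 3$ matrix. The rotation subgroups are $K\subset G$ and $K'\subset L_0$. Put
\[
\Xi(\ell)=\Xi(A)=\Avg_{|u|=1}|Au|^{-1}\ll(1+\log\|A\|)\,\|A\|^{-1}.
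\]
Let $a_t=\mathrm{diag}(e^t,e^{-t})\in G$, and let $T_t$ be the operator of averaging over $Ka_tK$. On $K$-invariant vectors, $T_t$ is a function $e_t(\cdot)$ of the Laplacian. This function decreases strictly on $[0,1/4]$ from $1$ to $\Xi(a_t)$, and is at most $\Xi(a_t)$ in absolute value beyond $1/4$. Moreover $e_t(\lambda)\gg e^{-(1-\sqrt{1-4\lambda})t}$ for $\lambda\leq 1/4$. All functions are real valued.

\medskip
\noindent\textbf{A word on background.} We use freely period coordinates, the Kontsevich--Zorich cocycle, Moore's ergodicity theorem and the Howe--Moore theorem.

\section{Translation surfaces and symplectic grids}\label{s.grids}

\subsection{The space of frames}

Let $\Gamma(2)\subset\Sp(4,\ZZ)$ be the principal congruence subgroup of level $2$, and set
\[
Y_0=\Sp(4,\RR)/\Gamma(2),\qquad Y=(\Sp(4,\RR)\ltimes\RR^4)/(\Gamma(2)\ltimes\ZZ^4).
\]
Thus $Y_0$ is the space of unimodular symplectic lattices $\Lambda\subset\RR^4$ with a level $2$ structure, and $Y$ is the torus bundle of \emph{grids} $\zeta+\Lambda$. Let $m$ be the Haar probability measure of $Y$. Each of the two factors $\RR^2$ acts uniquely ergodically on almost every fibre of $Y\to Y_0$. In particular $L$ is ergodic on $Y$.

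Let $\cM$ be the space of unit area surfaces $(M,\omega)\in\cH(1,1)$ with a chosen zero $Z$ and a level $2$ structure. It is a connected manifold, finite over $\cH(1,1)$. Weierstrass points correspond to odd quadratic forms on $H_1(M;\ZZ/2)$. We fix one such form on $(\ZZ/2)^4$, so that every $p\in\cM$ has a distinguished Weierstrass point $W$. If $\iota$ is the hyperelliptic involution, then $z=\int_W^Z\omega$ is half of a period from $\iota Z$ to $Z$. Hence $z$ and the absolute periods are period coordinates.

\begin{definition}
A \emph{frame} at $p\in\cM$ is a homomorphism $\eta:H_1(M,\{W,Z\};\ZZ)\to\RR^2$ such that $(\omega,\eta)$ is a symplectic isomorphism from $H_1(M;\RR)$ to $\RR^4$. Let $\cF$ be the space of pairs $x=(p,\eta)$. The grid $\Pi(x)\in Y$ is the image under $(\omega,\eta)$ of the set of classes of paths from $W$ to $Z$.
\end{definition}

The group $L$ acts simply transitively on the frames at $p$, and $G$ acts on $\cF$ by parallel transport of $\eta$. The map $\Pi:\cF\to Y$ is $G\times L$-equivariant, and period coordinates show that it is a local diffeomorphism. We write
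\[
\Pi_*v(y)=\sum_{x\in\Pi^{-1}(y)}v(x).
\]
If $v$ has compact support, the number of non-zero terms is bounded.

The pull-back under $\Pi$ of an $L$-invariant measure on $Y$ is locally the product of Haar measure on $L$ and a measure on $\cM$, which we call the \emph{induced} measure. The measure $\mu$ induced by $m$ is the Masur--Veech measure, and we normalise Haar measure on $L$ so that $\mu(\cM)=1$. As $\cM$ is connected, Hopf's argument shows that $\mu$ is ergodic.

For $u\in\RR^2$, let $p+u$ be the surface obtained by moving $z$ along the segment from $z$ to $z+u$, keeping the absolute periods fixed. It is defined on an open subset of $\cM\times\RR^2$, and for each $u$ it is defined for almost every $p$. On frames it covers the translation of $Y$ by $(u,0)$. It therefore preserves $\mu$, and $g(p+u)=gp+gu$. For a polygonal path $w$ in $\RR^2$, we denote by $w(p)$ the result of following its sides in turn. If all saddle connections of $p$ are longer than a suitable multiple of the diameter $s$ of a closed polygon $w$, then $w(p)=p$. The excluded set of surfaces has measure $O(s^2)$, see~\cite{MS}.

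\subsection{Surfaces with equal periods}

Let $\cR=L\backslash(\cF\times_Y\cF)$. A point of $\cR$ is a pair $(p,q)$ together with an isomorphism of relative homology groups which respects periods, intersection forms, boundary maps and level structures. Both projections $\cR\to\cM$ are local diffeomorphisms, and they pull an induced measure back to the same measure on $\cR$. For $\mu$, we call this $G$-invariant measure $\mu_\cR$.

For almost every $p$ the five periods are rationally independent, so the isomorphism is determined by $(p,q)$. Up to a null set, $\cR$ is thus an equivalence relation on $\cM$ with countable classes. Likewise, $L$ acts freely on a conull subset of $Y$.

Finally, let $\cF_0=N\backslash\cF$. The fibres of $\cF_0\to Y_0$ are surfaces with local coordinate $z$. We call them \emph{leaves}.

\begin{lemma}\label{l.conn}
Almost every leaf is connected. For almost every $(p,q)\in\cR$ there is a closed polygon $w$, with rational vertices, such that $w(p)=q$.
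\end{lemma}

\begin{proof}
Let $Q\cong\Sp(4,\RR)/L_0$ be the space of homomorphisms $\pi:\ZZ^4\to\RR^2$ of area one. For an injective $\pi\in Q$, let $\Sigma_\pi$ be the set of surfaces in $\cH(1,1)$ with a symplectic basis of homology in which the periods are $\pi$. The points of Siegel space at which $\pi$ is holomorphic form a copy of $\HH$. By Torelli's theorem in genus two, $\Sigma_\pi$ is obtained from this copy by removing the products of elliptic curves and the forms with a double zero. These form a countable closed set, so $\Sigma_\pi$ is connected.

Let $\widetilde\Sigma_\pi\to\Sigma_\pi$ be the covering given by the choice of a zero $Z$ and of the class $\delta$ of a path from $W$ to $Z$. It suffices to show that $\widetilde\Sigma_\pi$ is connected for almost every $\pi$. Indeed, it covers the corresponding leaf. Moreover, a pair in $\cR$ lifts to two points of $\widetilde\Sigma_\pi$ with the same value of $z$, and along a path joining them $z$ describes a closed curve.

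Let $I(\pi)\subset\ZZ^4$ be the group of classes $\gamma$ such that some loop in $\Sigma_\pi$ takes $(Z,\delta)$ to $(Z,\delta+\gamma)$. Such a loop adds $2\gamma$ to $\delta-\iota\delta$, and hence to every class of paths from $\iota Z$ to $Z$. This description does not involve $W$, so $I$ is $\Sp(4,\ZZ)$-equivariant.

Take a convex centrally symmetric decagon with consecutive sides $e_1,\dots,e_5$, where $e_1$ and $e_2$ are very short, and glue opposite sides. The sides form a basis of $H_1(M,\{Z,\iota Z\};\ZZ)$. The deformation $e_i\mapsto e_i+(-1)^iu$ fixes the absolute periods. It allows us to collapse either $e_1$ or $e_2$ through convex polygons, ending in $\cH(2)$. Near the end point the form is locally $(\xi^2-t)\,d\xi$, see~\cite{KZ}. One turn of $t$ around $0$ exchanges the zeros, fixes absolute classes, and sends the collapsing side $e_i$ to $-e_i$. The class $\gamma=e_1+e_2$ is absolute and primitive, and the two loops, performed in succession, send $e_1$ to $e_1-2\gamma$. So for a non-empty open set of $\pi$, the zeros can be exchanged and $\gamma\in I(\pi)$.

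By Moore's theorem, finite index subgroups of $\Sp(4,\ZZ)$ are ergodic on $Q$. Hence for almost every $\pi$ the zeros can be exchanged, and $\gamma\in I(\pi)+r\ZZ^4$ for every prime $r$. By equivariance the same is true for all primitive $\gamma$. Thus $I(\pi)$ surjects onto $(\ZZ/r)^4$ for every $r$, that is, $I(\pi)=\ZZ^4$.
\end{proof}

\subsection{Closed orbits and their spectrum}

Let $x$ be a frame at a surface in the $G$-orbit of a rescaled origami of degree $d$, let $\Pi(x)=\zeta+\Lambda$, and put $X=(G\times L)\Pi(x)$. We call $X$ an \emph{orbit of degree $d$}. The first projection $\Lambda_1$ of $\Lambda$ is a lattice of covolume $1/d$, and the first component of $\zeta$ lies in $\QQ\Lambda_1$. The second projection $\Lambda_2$ is then a lattice too, and $\Lambda$ has finite index in $\Lambda_1\oplus\Lambda_2$.

Consequently, up to conjugation by $N$, the stabiliser of the grid contains congruence subgroups of $\SL(\Lambda_1)$ and $\SL(\Lambda_2)$ and a lattice of $N$. So $X$ carries an invariant probability measure $m_X$. Each of the following spaces is the quotient of $\SL(2,\RR)$ by a congruence group: every $G$-orbit in $X$, the space $B=L\backslash X$, and the quotient by $N$ of every $L$-orbit $\beta\in B$. We denote by $m_\beta$ the invariant probability measure on the $L$-orbit $\beta$, and by $\Lambda_1(\beta)$ its first lattice.

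The measure $\mu_X$ induced by $m_X$ lives on a finite union $V$ of closed $G$-orbits in $\cM$, one of which covers the orbit of our origami. We have $\mu_X=\int_B\mu_\beta\,d\beta$, where $\mu_\beta$ is induced by $m_\beta$. Each $\mu_\beta$ is a multiple of the counting measure of a finite set $V_\beta$, and its mass does not depend on $\beta$. If $u\in\Lambda_1(\beta)$, there is $u'$ with $(u,u')\in\Lambda$, so translation by $(u,0)$ preserves the orbit $\beta$. Hence $p\mapsto p+u$ is an injective partially defined map of $V_\beta$ to itself.

The next lemma is Kazhdan's argument.

\begin{lemma}\label{l.kazhdan}
In a unitary representation of $\SL(2,\RR)\ltimes\RR^2$ without $\RR^2$-invariant vectors, any two $\SO(2)$-invariant vectors satisfy $|\la\ell\xi,\xi'\ra|\leq\Xi(\ell)\|\xi\|\|\xi'\|$.
\end{lemma}

\begin{proof}
The $\RR^2$-spectral measures of $\xi$ and $\xi'$ project to multiples of Lebesgue measure on the circle of directions. Decompose the inner product along thin sectors and apply the Cauchy--Schwarz inequality. In the limit we get $\|\xi\|\|\xi'\|$ times the mean of the square root of the derivative of the projective action, which is $\Xi(\ell)$.
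\end{proof}

\begin{lemma}\label{l.spec}
\begin{enumerate}
\item[i)] The norm of $T_t$ on mean zero functions in $L^2(Y)$ is at most $\Xi(a_t)$.
\item[ii)] The Laplacian of $G$ has no spectrum in $(0,3/16)$ on the $K$-invariant vectors of $L^2(X)$ or of $L^2(B)$.
\item[iii)] There is a function $\eps(A)$, independent of $X$ and $\beta$, which tends to $0$ as $A\to\infty$ in $L_0$, such that for $K'$-invariant $F,F'\in L^2(m_\beta)$,
\[
\Big|\la AF,F'\ra-\int F\,dm_\beta\int F'\,dm_\beta\Big|\leq\eps(A)\|F\|\|F'\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A unitary representation of $\Sp(4,\RR)$ without invariant vectors restricts to a tempered representation of the root subgroup $G$, see~\cite{Ho,Oh}. This gives \textbf{i)} on $L^2(Y_0)$. On the orthogonal complement of $L^2(Y_0)$, apply Lemma~\ref{l.kazhdan} to $G\ltimes(\RR^2\oplus0)$. Part \textbf{ii)} is Selberg's theorem. Part \textbf{iii)} follows from Selberg's theorem for $N$-invariant functions, and from Lemma~\ref{l.kazhdan} on their orthogonal complement.
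\end{proof}

Consider a sequence $X_n$ of orbits whose degrees tend to infinity, and write $m_n,\mu_n,V_n,B_n$ for the associated objects. Sets $E_n\subset V_n$ of positive measure are \emph{almost invariant} if $\mu_n(gE_n\triangle E_n)=o(\mu_n(E_n))$, uniformly for $g$ in compact sets. The following lemma is proved in Appendix~\ref{a.A}.

\begin{lemma}\label{l.equi}
\begin{enumerate}
\item[i)] If the $E_n$ are almost invariant, the normalised restrictions of $\mu_n$ to $E_n$ converge weakly to $\mu$.
\item[ii)] We have $m_n\to m$ and $\mu_n\to\mu$ weakly, with no loss of mass. Moreover $\mu_\beta\to\mu$ in probability for random $\beta\in B_n$.
\end{enumerate}
\end{lemma}

\section{Complementary series on the space of frames}\label{s.frames}

A frame $x$ identifies the symplectic complement of the tautological plane with $\RR^2$. The Hodge structure on this complement thus becomes a point $\varphi(x)\in\HH$. The map $\varphi$ is $L$-equivariant, and $g\mapsto\varphi(gx)$ is holomorphic on the Teichm\"uller disc $K\backslash G$. The hyperbolic norm $\|d\varphi\|$ of its derivative is a function on $\cM$.

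The Kontsevich--Forni formula~\cite{Fo} says that $\int\|d\varphi\|^2d\mu$ is the second Lyapunov exponent, and by M.~Bainbridge~\cite{Ba} this exponent equals $1/2$ in $\cH(1,1)$:
\begin{equation}\label{e.half}
\int_\cM\|d\varphi\|^2\,d\mu=\frac12 .
\end{equation}
The relative part of the Kontsevich--Zorich cocycle contributes an exponent $0$. So the $L$-valued cocycle defined by $\cF$ has exponents $1/2$, $0$, $-1/2$.

We use Oseledets' theorem in the following form. Let $x$ be a random point of a compact subset of $\cF$, lying over a surface whose law is absolutely continuous with respect to $\mu$. Let $g\in Ka_sK$ be random and independent of $x$. Then, with probability tending to one as $s\to\infty$,
\begin{equation}\label{e.osel}
\dist(\varphi(x),\varphi(gx))=s+o(s)\quad\text{and}\quad\|\ell^{\pm1}\|\leq e^{s/2+o(s)}
\end{equation}
for every $\ell\in L$ which takes $gx$ into a prescribed compact set. In particular, $L^2(\cF)$ contains no non-zero $G$-invariant vector.

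\begin{proposition}\label{p.eighth}
The Laplacian of $G$ on $K$-invariant vectors of $L^2(\cF)$ has spectrum in $[0,1/8]$.
\end{proposition}

\begin{proof}
Let $b(x)\in\RR^2$ be the difference between the value of $\eta$ on a path from $W$ to $Z$ and the integral over that path of the harmonic form with the same absolute periods as $\eta$. On each fibre of $\cF\to\cM$, Haar measure projects to a fixed multiple of $d\varphi\,db$. Consider
\[
v(x)=\chi(p)\,\psi(\varphi(x))\,\psi_1(b(x)/R).
\]
Here $\psi\in C_c^\infty(\HH)$ has Rayleigh quotient close to $1/4$, and $\psi_1\in C_c^\infty(\RR^2)$ is non-zero. To get $\chi$, take a function in $C_c(\cM)$ with values in $[0,1]$ which is $L^2$-close to $1$, and convolve it with a fixed smooth compactly supported bi-$K$-invariant probability density on $G$. Then $\chi-1$ and the gradient of $\chi$ along Teichm\"uller discs are small in $L^2$.

The gradient of the third factor is $O(1/R)$ on the support of $v$. Since $\varphi$ is conformal, $|\nabla(\psi\circ\varphi)|=\|d\varphi\|\cdot|\nabla\psi|\circ\varphi$. By~\eqref{e.half}, the Rayleigh quotient of $v$ can therefore be made arbitrarily close to $\frac12\cdot\frac14$.
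\end{proof}

We have $1-\sqrt{1/2}<0.3$. We can thus fix a large $\tau$ such that $S=T_{\tau/2}^2$ satisfies
\begin{equation}\label{e.S}
\|S\|_{L^2(\cF)}>\kappa:=e^{-0.3\tau},\qquad\|S\|_{L^2_0(Y)}\leq e^{-0.99\tau},
\end{equation}
where the second inequality comes from Lemma~\ref{l.spec}~i). We will need a pointwise version of the first one.

\begin{lemma}\label{l.sub}
For every $\eps_0>0$ there are a bounded measurable function $v\geq0$ on $\cF$ with compact support and a compact set $\cK\subset\cM$ such that $Sv\geq\kappa v$ almost everywhere, $\mu(\cK)>1-\eps_0$, and the fibres of $D=\{v\geq1\}$ over $\cK$ have Haar measure bounded away from zero.
\end{lemma}

\begin{proof}
Put $\mathcal E(v)=\kappa\|v\|^2-\la Sv,v\ra$. Choose a compact set $\Omega$ and a function $0\leq v_0\leq1_\Omega$ with $\mathcal E(v_0)<0$. Let $\Theta(v)=\min(1_\Omega,Sv/\kappa)$ and $v_j=\Theta^j(v_0)$. The function $v_{j+1}$ minimises $\kappa\|v\|^2-2\la Sv_j,v\ra$ among all $0\leq v\leq1_\Omega$. As $S$ is positive semidefinite, this gives $\mathcal E(v_{j+1})\leq\mathcal E(v_j)$. So $\|v_j\|^2\geq-\mathcal E(v_0)$ for all $j$.

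The map $\Theta$ is monotone. Hence the decreasing sequence $\Theta^j(1_\Omega)\geq v_j$ has a limit $v_\infty\neq0$, and $Sv_\infty\geq\kappa v_\infty$. Take $v=J\sum_{j\leq J}S^jv_\infty$. As $J\to\infty$, the sets $\{v\geq1\}$ increase to a set of positive measure which is $G$-invariant up to null sets. By ergodicity of $\mu$, it meets almost every fibre in positive measure. So a large $J$ works.
\end{proof}

\section{Invariant kernels on pairs of surfaces}\label{s.kernels}

\begin{definition}
A \emph{kernel} is a $G$-invariant measurable function $c:\cR\to[-1,1]$ which is symmetric and positive semidefinite on almost every equivalence class. We write $c(x,x')$ for its value on the surfaces underlying two frames, and put
\[
\la v,v'\ra_c=\int_Y\sum_{x,x'\in\Pi^{-1}(y)}c(x,x')\,v(x)\,v'(x')\,dm(y).
\]
\end{definition}

This form on $C_c(\cF)$ is positive semidefinite and $G\times L$-invariant, so it defines a unitary representation. The kernel $1$ gives the inner product of $\Pi_*v$ and $\Pi_*v'$ in $L^2(Y)$, while the indicator function of the diagonal gives that of $L^2(\cF)$. By Schur's theorem, the square of a kernel is a kernel.

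\begin{proposition}\label{p.rigid}
Let $c$ be a kernel and $k=c^2$. Suppose that for some non-zero $K'$-invariant function $v\geq0$ in $C_c(\cF)$,
\begin{equation}\label{e.decay}
\la Av,v\ra_k\to0\quad\text{as }A\to\infty\text{ in }L_0.
\end{equation}
Then $c=0$ almost everywhere off the diagonal.
\end{proposition}

We first make the decay quantitative. Then we show that, if $c\neq0$ off the diagonal, a surface is correlated with many distant surfaces lying in well spread directions. These are correlated with each other, and this will be incompatible with~\eqref{e.S}.

\subsection{The rate of decay}

\begin{lemma}\label{l.rate}
If~\eqref{e.decay} holds, then $\la\ell v,v\ra_k\ll_v\Xi(\ell)$ for all $\ell\in L$ and all bounded $v\geq0$ with compact support.
\end{lemma}

\begin{proof}
Let $P$ be the projection onto the $N$-invariant vectors in the representation defined by $k$. By the mean ergodic theorem, $\la Pv,v'\ra_k$ is the limit of the averages of $\la bv,v'\ra_k$ over large discs in $N$. For non-negative $v,v'$ it therefore lies between $0$ and the corresponding quantity for the kernel $1$. The latter is the inner product of the averages of $\Pi_*v$ and $\Pi_*v'$ over the fibres of $Y\to Y_0$. These averages are the integrals over leaves of $\bar v=\int_Nv$ and $\bar v'=\int_Nv'$. By the Radon--Nikodym theorem,
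\[
\la Pv,v'\ra_k=\int_{Y_0}\iint_{\text{leaf}\times\text{leaf}}\bar k(x,x')\,\bar v(x)\,\bar v'(x')
\]
for a $G\times L_0$-invariant function $0\leq\bar k\leq1$. We claim that $\bar k$ is constant.

Multiplying $v$ by functions on $Y_0$, we see that $\bar k$ is a positive semidefinite integral kernel on almost every leaf. On such a leaf, $\bar k(x,x')=\la\alpha(x),\alpha(x')\ra$ almost everywhere, for some bounded measurable map $\alpha$ into a separable Hilbert space. By Lebesgue's differentiation theorem, $\bar k$ determines $\|\alpha(x)\|$ almost everywhere. So $\Delta(x,x')=\|\alpha(x)-\alpha(x')\|^2$ is measurable and $G\times L_0$-invariant.

The function $u\mapsto\int_\cM\Delta(p,p+u)\,d\mu(p)$ on $\RR^2$ is then $G$-invariant, hence constant almost everywhere. Its averages over small discs around $0$ tend to zero, again by Lebesgue's theorem. So it vanishes, and $\alpha$ is locally constant. By Lemma~\ref{l.conn}, $\bar k$ is a function on $Y_0$, and by Moore's theorem it is constant.

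Now let $v$ be $K'$-invariant. Lemma~\ref{l.kazhdan} gives
\[
\la\ell v,v\ra_k=\la\ell Pv,v\ra_k+O_v(\Xi(\ell)).
\]
As $\ell\to\infty$ in $L_0$, the first term on the right tends to $\bar k\cdot(\int v)^2$, by the Howe--Moore theorem on $Y_0$. So~\eqref{e.decay} forces $\bar k=0$, that is, $P=0$. A general $v$ is dominated by a $K'$-invariant function in $C_c(\cF)$, and $k\geq0$.
\end{proof}

\subsection{A well spread family of partners}

Suppose from now on that Proposition~\ref{p.rigid} fails. Then there are $\gamma>0$ and a compact set $\cC\subset\cR$ of positive measure, disjoint from the diagonal, on which $|c|\geq\gamma$. Both projections $\cC\to\cM$ have at most $N_0$ points in each fibre, for some $N_0$. Let $v$, $D$ and $\cK$ be given by Lemma~\ref{l.sub} with $\eps_0=\mu_\cR(\cC)/10N_0$.

Let $s$ be a large parameter. Implied constants may depend on all the previous choices, but not on $s$. Put
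\[
\sigma=0.99\,s,\qquad\cB=\{\ell\in L:\|\ell\|,\|\ell^{-1}\|\leq e^{1.01s}\}.
\]
For $(p,q)\in\cR$, choose frames $x,x'$ with the same grid. The \emph{distance} and the \emph{direction} from $p$ to $q$ are those from $\varphi(x)$ to $\varphi(x')$ in $\HH$.

\begin{lemma}\label{l.spread}
For large $s$ there is a function $h\geq0$ on $\cR$ with $\int h\,d\mu_\cR\gg1$ and the following properties almost everywhere.
\begin{enumerate}
\item[A)] If $h(p,q)>0$, then $p,q\in\cK$, $|c(p,q)|\geq\gamma$, and the distance from $p$ to $q$ is at least $2\sigma-O(1)$.
\item[B)] If $h(p,q)>0$, and $x_0,x_1\in D$ lie over $p,q$, then $\Pi(x_1)\in\cB\,\Pi(x_0)$.
\item[C)] For every arc $I$ of directions at $p$, the sum of $h(p,q)$ over all $q$ with direction in $I$ is $\ll|I|+e^{-\sigma}$. In particular $h\ll e^{-\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $h(p,q)=0$ unless $p,q\in\cK$ and the conclusion of B) holds. Otherwise let $h(p,q)$ be the probability that a random $g\in Ka_sK$ satisfies two conditions:
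\begin{itemize}
\item $(gp,gq)\in\cC$;
\item the point $\varphi(gx)$ is at distance at least $\sigma$ from both $\varphi(x)$ and $\varphi(x')$, and at distance at most $C_0$ from the geodesic segment joining them.
\end{itemize}
The constant $C_0$ is chosen below. Properties A) and B) are clear, as $c$ is invariant.

To estimate $\int h$, we start from a random pair $(p_0,q_0)\in\cC$, with frames $\tilde x,\tilde x'$ in a compact set having the same grid, and let $(p,q)=g^{-1}(p_0,q_0)$. Almost surely $\varphi(\tilde x)\neq\varphi(\tilde x')$. Otherwise, by Torelli's theorem, the two marked surfaces would differ only in the choice of the zero and of the path from $W$, which gives a rational relation among the periods.

The two holomorphic maps $g\mapsto\varphi(g\tilde x)$ and $g\mapsto\varphi(g\tilde x')$ are thus distinct. View them as bounded functions on the disc. By the theorems of Fatou and Riesz, they have distinct limits along almost every ray, and by~\eqref{e.osel} these limits lie on the boundary. So, if $C_0$ is large, the segment joining $\varphi(g^{-1}\tilde x)$ to $\varphi(g^{-1}\tilde x')$ passes within $C_0$ of $\varphi(\tilde x)$ with probability at least $9/10$, for all large $s$. By our choice of $\eps_0$, we have $p,q\in\cK$ with probability at least $8/10$. By~\eqref{e.osel}, the conditions on the distances and B) fail with probability $o(1)$, because the element of $L$ in B) is a product of two elements as in~\eqref{e.osel}. Hence $\int h\gg1$.

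For C), place $\varphi(x)$ at the centre of the disc. Each $g$ contributes to at most $N_0$ partners $q$. If it contributes to one with direction in $I$, then $\varphi(gx)$ is at Euclidean distance $O(e^{-\sigma})$ from the boundary arc $I$. At such points, the harmonic measure of a suitable arc of length $O(|I|+e^{-\sigma})$ is $\gg1$. The composition of this harmonic function with $\varphi$ is harmonic on the Teichm\"uller disc. Its mean over $g\in Ka_sK$ is therefore its value at the centre, which is $O(|I|+e^{-\sigma})$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.rigid}}

Let $j$ be a large integer and $s=j\tau/3$. Then $\kappa^j=e^{-0.9s}$, and $S^j$ has norm at most $e^{-2.97s}$ on $L^2_0(Y)$. Write $S^jF(x)=\mathbb E\,F(gx)$ for a random element $g\in G$. For $x\in D$ we have $S^jv(x)\geq\kappa^j$, so the random variable $U_x=\kappa^jv(gx)/S^jv(x)$ satisfies
\[
0\leq U_x\leq v(gx)\ll1,\qquad\mathbb E\,U_x=\kappa^j.
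\]
For $x\in D$ over $p$, let $\nu_x$ be the measure on $D$ which, on the fibre over each partner $q$ of $p$, is $h(p,q)$ times Haar measure. Its mass $|\nu_x|$ is $O(1)$, and $\int_D|\nu_x|\,dx\gg1$. We estimate in two ways the quantity
\[
\mathcal I=\int_D\iint k(x_1,x_2)\;\mathbb E\,[U_{x_1}U_{x_2}]\;d\nu_x(x_1)\,d\nu_x(x_2)\,dx.
\]

\smallskip\noindent\emph{Lower bound.} On the class of $p$, write $c(q,q')=\la\xi_q,\xi_{q'}\ra$ with $\|\xi_q\|\leq1$. Let $\nu$ be a finite measure on those $q$ for which $|c(p,q)|\geq\gamma$. With a suitable sign for each $q$,
\[
\gamma|\nu|\leq\Big\la\xi_p,\int\pm\xi_q\,d\nu\Big\ra\leq\Big(\iint|c|\,d\nu\,d\nu\Big)^{1/2}.
\]
Hence $\iint k\,d\nu\,d\nu\geq\gamma^4|\nu|^2$. We apply this to $\nu=U\nu_x$, and use the Cauchy--Schwarz inequality in $g$ and then in $x$. This gives
\begin{equation}\label{e.lower}
\mathcal I\gg\kappa^{2j}=e^{-1.8s}.
\end{equation}

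\smallskip\noindent\emph{Upper bound.} Let $\vartheta$ be the angle at $p$ between the directions of the surfaces underlying $x_1$ and $x_2$. By C), the triples with $\vartheta\leq e^{-\sigma}$ contribute
\begin{equation}\label{e.near}
\ll\kappa^je^{-\sigma}=e^{-1.89s}.
\end{equation}
For the other triples we use~\eqref{e.S} on $Y$. Given $\ell_1,\ell_2\in\cB$, define
\[
H(y)=\sum h(x,x_1)\,h(x,x_2),\qquad\Psi(y)=\sum k(x_1,x_2)\,v(x_1)\,v(x_2).
\]
The first sum is over $x,x_1,x_2\in D$ lying above $y,\ell_1y,\ell_2y$ with $\vartheta>e^{-\sigma}$. The second is over all $x_1,x_2$ lying above $\ell_1y,\ell_2y$. Both have boundedly many non-zero terms. Since $k$ is invariant and $G$ commutes with $L$, we have $k(x_1,x_2)U_{x_1}U_{x_2}\leq\Psi(gy)$. By B), the remaining part of $\mathcal I$ is thus at most
\begin{equation}\label{e.far}
\iint_{\cB^2}\la H,S^j\Psi\ra\leq\iint_{\cB^2}\Big(\int H\,dm\int\Psi\,dm+e^{-2.97s}\,\|H\|_2\,\|\Psi\|_2\Big).
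\end{equation}
Lemma~\ref{l.rate} gives $\|\Psi\|_2^2\ll\int\Psi\,dm\ll\Xi(\ell_2\ell_1^{-1})$.

Consider the first term of~\eqref{e.far}. For a triple counted by $H$, the distance between the two partners is $2\log\|A\|+O(1)$, where $A$ is the linear part of $\ell_2\ell_1^{-1}$. By A) and the hyperbolic law of cosines, this distance is at least $4\sigma-2\log(1/\vartheta)-O(1)$. So $\Xi(\ell_2\ell_1^{-1})\ll se^{-2\sigma}/\vartheta$. Summing over dyadic ranges of $\vartheta$ with the help of C), we find that the first term is
\begin{equation}\label{e.first}
\ll s^2e^{-2\sigma}=s^2e^{-1.98s}.
\end{equation}

For the second term, note that $H\ll e^{-2\sigma}$ and $\iint_{\cB^2}\int H\,dm\ll1$. Hence $\iint_{\cB^2}\|H\|_2^2\ll e^{-2\sigma}$. As $\cB$ is bi-$K'$-invariant, the functional equation of $\Xi$ gives
\[
\iint_{\cB^2}\Xi(\ell_2\ell_1^{-1})=\Big(\int_\cB\Xi\Big)^2.
\]
Put $R=e^{1.01s}$. The matrices $A$ with $\|A\|\asymp a\leq R$ have Haar measure $O(a^2)$. For each of them, the conditions $|b|,|A^{-1}b|\leq R$ define a set of area $O(R^2/a)$. So $\int_\cB\Xi\ll s^2R^2$. By the Cauchy--Schwarz inequality, the second term is
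\begin{equation}\label{e.second}
\ll e^{-2.97s}\,e^{-\sigma}\,s^2R^2=s^2e^{-1.94s}.
\end{equation}
For large $s$, the bounds~\eqref{e.near}, \eqref{e.first} and~\eqref{e.second} contradict~\eqref{e.lower}.\qed

\section{The kernel of an almost invariant sequence}\label{s.decay}

Let $X_n$ be orbits with degrees tending to infinity. Let $E_n\subset V_n$ be almost invariant sets with $\theta_n=\mu_n(E_n)/\mu_n(V_n)\leq1/2$, and put
\[
f_n=\frac{1_{E_n}-\theta_n}{\sqrt{\theta_n(1-\theta_n)}}.
\]
Then $\|gf_n-f_n\|_2\to0$ uniformly on compact sets, and $f_n^2\mu_n\to\mu$ by Lemma~\ref{l.equi}. The fibre integrals of $f_n$ are almost invariant functions of mean zero on $B_n$. So Lemma~\ref{l.spec}~ii) gives
\begin{equation}\label{e.mean}
\int_{B_n}\Big(\int f_n\,d\mu_\beta\Big)^2d\beta\to0.
\end{equation}

Pull $\mu_n$ back to $\cR$ and multiply it by $f_n(p)f_n(q)$, which is at most $\frac12(f_n(p)^2+f_n(q)^2)$ in absolute value. After passing to a subsequence, these measures converge vaguely to $c\,\mu_\cR$, where $c$ is symmetric and $G$-invariant, $|c|\leq1$, and $c=1$ on the diagonal. In other words,
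\begin{equation}\label{e.limit}
\la\Pi_*(f_nv),\Pi_*(f_nv')\ra_{L^2(m_n)}\to\la v,v'\ra_c\qquad\text{for all }v,v'\in C_c(\cF).
\end{equation}
The limit form is positive semidefinite. Localising over $Y$, we see that $c$ is a kernel. We may also assume that $\theta_n$ converges.

\begin{proposition}\label{p.decay}
The kernel $c$ satisfies~\eqref{e.decay}.
\end{proposition}

If $\theta_n\to0$, this is easy. In that case $f_n\geq-o(1)$. Hence $c\geq0$, and~\eqref{e.mean} holds with $|f_n|$ in place of $f_n$. By Lemma~\ref{l.spec}~iii),
\[
\la Av,v\ra_{c^2}\leq\la Av,v\ra_c\leq\eps(A)\la v,v\ra_c
\]
for every $K'$-invariant $v\geq0$. In the rest of this section we assume that $\lim\theta_n>0$, so that the $f_n$ are uniformly bounded.

\subsection{Two independent surfaces}

Let $\mu_n^{(2)}=\int_{B_n}\mu_\beta\otimes\mu_\beta\,d\beta$. By Lemma~\ref{l.equi}, it converges to $\mu\otimes\mu$. The lattice $\Lambda_1(\beta)$ is a Haar random lattice whose covolume tends to zero, so its covering radius tends to zero in probability. For $\rho>0$ and a function $\Psi$ of two points $p,q\in V_\beta$, put
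\[
M_\rho\Psi(p,q)=\Avg_{u\in\Lambda_1(\beta),\,|u|\leq\rho}\Psi(p+u,q+u).
\]
Terms which are not defined count as zero. Limits in $n$ are now taken along a fixed non-principal ultrafilter.

\begin{lemma}\label{l.two}
For every $\rho>0$, $M_\rho(f_n\otimes f_n)\to0$ in $L^2(\mu_n^{(2)})$.
\end{lemma}

\begin{proof}
Let $\mathfrak H$ be the Hilbert space obtained by completing the space of uniformly bounded sequences $(\Psi_n)$ for the limit of the $L^2(\mu_n^{(2)})$-norms. The vector $F=(f_n\otimes f_n)$ is fixed by $G$.

A \emph{field} is a sequence $u$ of measurable maps $\beta\mapsto u_n(\beta)\in\Lambda_1(\beta)$. Simultaneous translation of $p$ and $q$ by $u$ defines a contraction $R_u$ of $\mathfrak H$, with adjoint $R_{-u}$. So $M_\rho$ is a self-adjoint contraction. Let $\mathfrak H_0$ be the closed $G$-invariant subspace of those $\Psi$ for which $\sup_{|u|\leq s}\|R_u\Psi-\Psi\|\to0$ as $s\to0$. Let $\Phi$ be the projection of $F$ onto $\mathfrak H_0$. It is fixed by $G$.

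\smallskip\noindent\emph{Step 1: $M_\rho\mathfrak H\subset\mathfrak H_0$.} For almost every $(p,u)$, the variable $z$ can be moved freely in some neighbourhood of the segment from $z$ to $z+u$. Hence $(p+u')+u=p+(u+u')$ for all $|u'|\leq s$, on an open set of pairs $(p,u)$ whose complement in $\{|u|\leq\rho\}$ has measure tending to zero with $s$. Moreover, shifting the disc $|u|\leq\rho$ by $u'$ changes a proportion $O(s/\rho)$ of its lattice points in the limit. This proves the claim for bounded sequences, and these are dense.

As $M_\rho$ is self-adjoint, it vanishes on $\mathfrak H_0^\perp$. So $M_\rho F=M_\rho\Phi$, and this tends to $\Phi$ as $\rho\to0$. In particular $\Phi$ is represented by a uniformly bounded sequence $\Phi_n$. It remains to show that $\Phi=0$.

\smallskip\noindent\emph{Step 2: moving both surfaces.} Let $u$ be a field converging in probability to a vector $u_0\in\RR^2$. For all $g\in G$ we have $\|R_u\Phi-\Phi\|=\|R_{gu}\Phi-\Phi\|$. The vector $gu_0$ can be made arbitrarily short, and changing a field on sets whose measure tends to zero does not change the operator. Since $\Phi\in\mathfrak H_0$, we get $R_u\Phi=\Phi$.

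For a polygonal path $w$, let $w_\beta$ be the path obtained by rounding its vertices to $\Lambda_1(\beta)$. We have shown that
\begin{equation}\label{e.both}
\Phi_n(w_\beta(p),w_\beta(q))-\Phi_n(p,q)\to0\quad\text{in measure}.
\end{equation}

\smallskip\noindent\emph{Step 3: moving one surface.} For a closed polygon $w$, put
\[
e(w)=\lim_n\int|\Phi_n(w_\beta(p),q)-\Phi_n(p,q)|\,d\mu_n^{(2)}.
\]
This quantity is subadditive under concatenation. By~\eqref{e.both}, it is unchanged if $w$ is conjugated by a polygonal path. It is also unchanged if a vertex is inserted on a side, since this alters $w_\beta(p)$ with probability tending to zero.

Let $w$ be a triangle of diameter $s$. If $w_\beta(p)=p$, the integrand vanishes. If $w_\beta(q)=q$, it tends to zero in measure by~\eqref{e.both}. So only pairs in which \emph{both} surfaces have a saddle connection of length $O(s)$ contribute, and $e(w)\ll s^4$. An arbitrary triangle is a product of $r^2$ conjugates of triangles of diameter $O(1/r)$. Letting $r\to\infty$, we get $e(w)=0$ for all triangles, and then for all closed polygons.

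The pairs $(p,p')\in\cR$ which are joined by a given closed polygon $w$, compatibly with the isomorphism in homology, form an open set. On a compact part of it, $p'=w_\beta(p)$ as soon as $\Lambda_1(\beta)$ is fine enough. By Lemma~\ref{l.conn}, countably many of these open sets cover almost all of $\cR$. Therefore
\begin{equation}\label{e.one}
\Phi_n(p',q)-\Phi_n(p,q)\to0
\end{equation}
in measure, for $(p,p')$ in any compact subset of $\cR$ and $p,p',q\in V_\beta$.

\smallskip\noindent\emph{Step 4: conclusion.} Let $v\geq0$ in $C_c(\cF)$ be $K'$-invariant. For $q\in V_\beta$ and $i=0,1,2$, put $J_i=\Pi_*(v\,\Phi_n(\cdot,q)^i)\in L^2(m_\beta)$. For fixed $A\in L_0$, \eqref{e.one} shows that $\la AJ_1,J_1\ra-\la AJ_0,J_2\ra$ tends to zero on average over $(\beta,q)$. Apply Lemma~\ref{l.spec}~iii) to both terms and let $A\to\infty$. We obtain
\[
\lim_n\iint\Big(\int J_0\,dm_\beta\int J_2\,dm_\beta-\Big(\int J_1\,dm_\beta\Big)^2\Big)\,d\mu_\beta(q)\,d\beta=0.
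\]
Now let the fibre integrals of $v$ increase to $1$ on $\cM$. This gives $\|\Phi\|=\|\mathsf I\Phi\|$, where $\mathsf I$ denotes integration of the first variable against $\mu_\beta$. Finally, $p\mapsto p+u$ preserves $\mu_\beta$, and is defined with probability tending to one. So~\eqref{e.mean} gives $\mathsf IM_\rho F=0$ for all $\rho$. Hence $\mathsf I\Phi=0$ and $\Phi=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.decay}}

Choose a non-zero $K'$-invariant function $v\geq0$ in $C_c(\cF)$ such that $\Pi$ is injective on its support. Put $F_n=\Pi_*(f_nv)$ and fix $A\in L_0$. By~\eqref{e.limit}, the measures $F_n\cdot AF_n\,m_n$ converge vaguely to $c_A\,m$ for some function $c_A$. By injectivity, the sum defining $c_A(y)$ has at most one term, so
\[
\|c_A\|_2^2=\la Av^2,v^2\ra_{c^2}.
\]

Let $F_n^u(y)=F_n(y+(u,0))$. Below, $u$ and $u'$ range over the vectors of $\Lambda_1(\beta)$ of length at most $\rho$. These translations preserve $m_\beta$, and for small $\rho$ they barely change a given test function in $C_c(Y)$. Hence
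\[
\|c_A\|_2^2\leq\liminf_{\rho\to0}\,\lim_n\,\big\|\Avg_uF_n^u\cdot AF_n^u\big\|^2_{L^2(m_n)}.
\]
Expand the square, and apply Lemma~\ref{l.spec}~iii) to the bounded $K'$-invariant functions $F_n^uF_n^{u'}$. Up to an error $O(\eps(A))$, the squared norm equals
\begin{multline*}
\int_{B_n}\Avg_{u,u'}\Big(\int F_n^uF_n^{u'}\,dm_\beta\Big)^2d\beta\\
=\int_{B_n}\iint\Big(\Avg_uF_n^u(y)F_n^u(y')\Big)^2dm_\beta(y)\,dm_\beta(y')\,d\beta.
\end{multline*}
Since $v$ is uniformly continuous, the inner average equals
\[
\sum_{x\in\Pi^{-1}(y),\ x'\in\Pi^{-1}(y')}v(x)\,v(x')\,M_\rho(f_n\otimes f_n)(x,x')
\]
up to an error which tends to zero with $\rho$, uniformly in $n$. By Lemma~\ref{l.two}, we conclude that $\|c_A\|_2^2\ll\eps(A)$. So~\eqref{e.decay} holds for the function $v^2$.\qed

\section{Proof of Theorem~\ref{t.A}}\label{s.proof}

\begin{proposition}\label{p.main}
If the degrees of $X_n$ tend to infinity, there are no almost invariant sets $E_n\subset V_n$ with $\mu_n(E_n)\leq\mu_n(V_n)/2$.
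\end{proposition}

\begin{proof}
Suppose that there are such sets, and form $f_n$ and $c$ as in Section~\ref{s.decay}. By Propositions~\ref{p.decay} and~\ref{p.rigid}, $c$ is the indicator function of the diagonal. So the limit in~\eqref{e.limit} is the inner product of $L^2(\cF)$.

Let $\mathsf W=(1-T_1)\big(T_1-e_1(3/16)\big)$. By Lemma~\ref{l.spec}~ii), $\mathsf W\leq0$ on $L^2(X_n)$. For $v\in C_c(\cF)$, the almost invariance of $f_n$ gives
\[
\mathsf W\,\Pi_*(f_nv)=\Pi_*(f_n\,\mathsf Wv)+o(1)\quad\text{in }L^2(m_n).
\]
By~\eqref{e.limit}, $\mathsf W\leq0$ on $L^2(\cF)$ as well. So the Laplacian on $K$-invariant vectors of $L^2(\cF)$ has no spectrum in $(0,3/16)$. If $0$ were in the spectrum, it would be isolated and thus an eigenvalue, but $L^2(\cF)$ has no invariant vector. This contradicts Proposition~\ref{p.eighth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}]
Suppose that \textbf{i)} fails. Then there are origamis with degrees tending to infinity and $\lambda_1\to0$. Lifting their orbits to $\cM$, we get orbits $X_n$ and almost invariant unit vectors of mean zero in $L^2(V_n)$.

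We pass to sets by Cheeger's argument. Subtract a median, keep the larger of the positive and negative parts, and square it. The result is almost invariant in $L^1$, and is supported on at most half of $V_n$. By the layer cake formula, one of its level sets $E_n$ satisfies
\[
\int_\Omega\mu_n(gE_n\triangle E_n)\,dg=o(\mu_n(E_n)),
\]
where $\Omega$ is a fixed compact neighbourhood of the identity. The integrand is subadditive in $g$, so the $E_n$ are almost invariant. This contradicts Proposition~\ref{p.main}.

For \textbf{ii)}, the orbit of a reduced origami with Veech group $\Gamma$ is $\SL(2,\ZZ)/\Gamma$. Almost invariant vectors of mean zero on such orbits induce almost invariant vectors of mean zero on $G/\Gamma$. So \textbf{i)} gives expansion for reduced origamis of degree at least $d_0$. These include all but finitely many primitive origamis, and finitely many connected graphs do not affect expansion.
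\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.A}]
Expanders have logarithmic diameter, and $\lambda_1\cdot\mathrm{area}\leq8\pi\cdot\mathrm{gonality}$, see~\cite{Ab}. This settles the case $d\geq d_0$.

If $d<d_0$, the Veech group lies in the congruence subgroup of $\SL(2,\ZZ)$ which preserves $\Lambda_1$ and the difference of the branch points up to sign. Its index there is bounded, because a torus has boundedly many covers of degree less than $d_0$ with two given branch points. For congruence groups both estimates follow from Selberg's theorem. They pass to connected covers of bounded degree, at the cost of a constant.
\end{proof}

\begin{remark}
Proposition~\ref{p.main} also applies to invariant sets. So for orbits $X$ of large degree, $V$ is a single closed $G$-orbit. The classification of these Teichm\"uller curves, which is the subject of the parity conjecture~\cite{Du}, is thereby reduced to that of the orbits $X$.
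\end{remark}

\appendix

\section{Equidistribution of almost invariant sets}\label{a.A}

\begin{proof}[Proof of Lemma~\ref{l.equi}]
\textbf{i)} Let $\nu_n$ be the normalised restriction of $\mu_n$ to $E_n$. Let $\mathcal N$ be a proper orbit closure in $\cH(1,1)$, or the empty set. By~\cite{Mc3}, the surfaces in $\mathcal N$ are eigenforms of a single discriminant. Those of $V_n$ have discriminant $d_n^2$, where $d_n$ is the degree of $X_n$. So $V_n$ avoids $\mathcal N$ for large $n$.

Let $h$ be the logarithm of the function $f_{\mathcal N}$ of~\cite[Proposition~2.13]{EMM}. It is finite off $\mathcal N$, and its sublevel sets are relatively compact in the complement of $\mathcal N$. By that proposition and Jensen's inequality, there are $t$ and $C$ such that $|h(gp)-h(p)|\leq C$ for all $g\in Ka_tK$, and $T_th\leq h-1$ on $\{h\geq C\}$.

For $R\geq C$, let $h_R=\max(h,R)$. In the integral of $h_R(gp)-h_R(p)$ over $p\in E_n$ and $g\in Ka_tK$, the part where $gp\in E_n$ cancels by symmetry. So $\int(T_th_R-h_R)\,d\nu_n=o(1)$. The integrand is at most $-1$ where $h\geq R+C$, vanishes where $h\leq R-C$, and is at most $C$ everywhere. Hence
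\[
\nu_n(h\geq R+C)\leq C\,\nu_n(|h-R|<C)+o(1).
\]
Averaging over $R=2C,4C,\dots,2jC$, we get $\nu_n(h\geq(2j+1)C)\leq C/j+o(1)$.

So every limit of the $\nu_n$ is a $G$-invariant probability measure which gives no mass to any of the countably many proper orbit closures. By the classification of invariant measures~\cite{Mc3,EM}, it projects to the Masur--Veech measure. By ergodicity it equals $\mu$.

\textbf{ii)} Taking $E_n=V_n$, we see that all $X_n$ meet a fixed compact set. Their images in $Y_0$ are closed orbits of $G\times L_0$, each of which occurs only finitely often. The group $G\times L_0$ is generated by unipotents, and is a maximal connected subgroup of $\Sp(4,\RR)$ of finite index in its normaliser. By the theorem of Mozes and Shah~\cite{MoS}, these orbits become equidistributed in $Y_0$. Any limit of the $m_n$ is thus $N$-invariant and projects to Haar measure, so it equals $m$.

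As $\Pi$ is a local diffeomorphism, $\mu_n\to\mu$ vaguely, and by \textbf{i)} the total masses converge to $1$. Finally, the $m_\beta$ are $L$-invariant, and their average tends to the $L$-ergodic measure $m$. So $m_\beta\to m$ in probability. The same follows for $\mu_\beta$, whose mass is that of $\mu_n$.
\end{proof}

\begin{thebibliography}{EMM}

\bibitem[Ab]{Ab} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996), 1005--1011.

\bibitem[AG]{AG} A.~Avila and S.~Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).

\bibitem[AGY]{AGY} A.~Avila, S.~Gou\"ezel and J.-C.~Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem[Ba]{Ba} M.~Bainbridge, \emph{Euler characteristics of Teichm\"uller curves in genus two}, Geom. Topol. 11 (2007).

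\bibitem[BS]{BS} M.~Burger and P.~Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).

\bibitem[CDF]{CDF} G.~Calsamiglia, B.~Deroin and S.~Francaviglia, \emph{A transfer principle: from periods to isoperiodic foliations}, Geom. Funct. Anal. 33 (2023).

\bibitem[Du]{Du} E.~Duryev, \emph{Teichm\"uller curves in genus two: square-tiled surfaces and modular curves}, arXiv:1905.09312.

\bibitem[EM]{EM} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $\SL(2,\RR)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\SL(2,\RR)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem[Fo]{Fo} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem[Ho]{Ho} R.~Howe, \emph{On a notion of rank for unitary representations of the classical groups}, in: Harmonic analysis and group representations, Liguori, 1982.

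\bibitem[JM1]{JM1} L.~Jeffreys and C.~Matheus, \emph{Non-planarity of $\SL(2,\ZZ)$-orbits of origamis in $\cH(2)$}, arXiv:2107.08786.

\bibitem[JM2]{JM2} L.~Jeffreys and C.~Matheus, \emph{Euler characteristics of $\SL(2,\ZZ)$-orbit graphs of origamis}, arXiv:2602.21984.

\bibitem[KM]{KM} A.~Kappes and M.~M\"oller, \emph{Cutting out arithmetic Teichm\"uller curves in genus two via Theta functions}, arXiv:1504.00470.

\bibitem[KZ]{KZ} M.~Kontsevich and A.~Zorich, \emph{Connected components of the moduli spaces of Abelian differentials with prescribed singularities}, Invent. Math. 153 (2003).

\bibitem[MS]{MS} H.~Masur and J.~Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).

\bibitem[MW]{MW} C.~Matheus and G.~Weitze-Schmith\"usen, \emph{Explicit Teichm\"uller curves with complementary series}, arXiv:1109.0517.

\bibitem[Mc1]{Mc1} C.~McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003).

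\bibitem[Mc2]{Mc2} C.~McMullen, \emph{Teichm\"uller curves in genus two: torsion divisors and ratios of sines}, Invent. Math. 165 (2006).

\bibitem[Mc3]{Mc3} C.~McMullen, \emph{Dynamics of $\SL_2(\RR)$ over moduli space in genus two}, Ann. of Math. 165 (2007).

\bibitem[Mc4]{Mc4} C.~McMullen, \emph{Moduli spaces of isoperiodic forms on Riemann surfaces}, Duke Math. J. 163 (2014).

\bibitem[MoS]{MoS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[Oh]{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem[Ra]{Ra} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem[Se]{Se} A.~Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).

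\bibitem[Sh]{Sh} Y.~Shalom, \emph{Expanding graphs and invariant means}, Combinatorica 17 (1997).

\bibitem[Wi]{Wi} K.~Winsor, \emph{Dynamics of the absolute period foliation of strata of holomorphic 1-forms}, arXiv:2109.12669.

\end{thebibliography}

\end{document}
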